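\documentclass[a4paper, 10pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bfP}{\mathbb{P}}
\newcommand{\cQ}{\overline{\mathbb{Q}}}
\newcommand{\ma}{\mathbf}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\mcf}{\mathcal{F}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{con}{Conjecture}

\begin{document}

\title{Counting Rational Points off the Lines\\ of a Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F\in\Z[x_1,\ldots,x_n]$ be a non-zero form of degree $d$. We show that the rational points of height at most $B$ on $F=0$, other than those on lines in the hypersurface, number $O(B^{\theta_n+\ve})$. The exponent $\theta_n$ is explicit, is less than $n-2$ for every $n\geq 4$, and satisfies
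$$
\theta_n=n-1-\log n-\gamma+o(1),
$$
where $\gamma$ is Euler's constant. When $F$ is non-singular and $d\geq 2^{n-1}$ we bound the number of all rational points by $O(B^{n/2+\ve})$. The implied constants depend only on $d$, $n$ and $\ve$.
\end{abstract}

\section{Introduction}\label{intro}

Let $n\geq 3$, and let $X\subset\bfP^{n-1}$ be the zero locus of a non-zero form $F\in\Z[x_1,\ldots,x_n]$ of degree $d$. For $B\geq 1$ we write $N(F;B)$ for the number of primitive vectors $\x\in\Z^n$ with $F(\x)=0$ and $\max_i|x_i|\leq B$. We write $N_1(F;B)$ for the number of these for which the point $[\x]$ lies on no line contained in $X$. Lines, like all our varieties, are taken over $\cQ$. Unless we say otherwise, implied constants depend only on $d$, $n$ and an arbitrary $\ve>0$.

Browning and Heath-Brown \cite[Theorem 2]{bhb} proved that
\begin{equation}\label{old}
N_1(F;B)=O(B^{n-2+\ve})
\end{equation}
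for irreducible $F$. They deduced the same bound for $N(F;B)$ when $X$ is not a union of lines, and they also obtained it when $n\leq 5$ and $d\geq 2$. This ``dimension growth'' bound for $N(F;B)$ has since been extended to every irreducible $F$ of degree $d\geq2$. The case $d=2$ is due to Heath-Brown \cite{annal}, the case $d\geq 6$ to Browning, Heath-Brown and Salberger \cite{bhbs}, and the case $d\geq 4$ to Salberger \cite{sal}. Uniformity for $d=3$ is the subject of a recent preprint of Huang and Liu \cite{hl}.

The exponent $n-2$ cannot be lowered for $N(F;B)$, because $X$ may contain a rational linear divisor. There is no such obstacle in (\ref{old}). A general projection of the quadratic Veronese embedding of $\bfP^{n-2}$ is a hypersurface in $\bfP^{n-1}$ with $N_1(F;B)\gg_F B^{(n-1)/2}$, and the conjectures of Batyrev and Manin \cite{bm} suggest that this is the worst case. Thus one expects the following.

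\begin{con}
For every $F$ we have $N_1(F;B)=O(B^{(n-1)/2+\ve})$.
\end{con}

For $n=3$ this is (\ref{old}). For $n=4$ Salberger obtains the exponent $\sqrt3$ for cubic surfaces \cite{sal}, and $12/7$ if they are non-singular \cite{salcubic}. For larger $n$ the strongest results concern non-singular forms. Verzobio \cite{verz} has $N(F;B)\ll B^{n-3+\ve}$ for $n\geq5$ and $d\geq 50$, and Marmon \cite{marmon} has $N(F;B)\ll B^{n-4+O(1/n)}$ for $d\geq4$. Salberger and Wooley \cite{sw} reach bounds of square-root strength, but only when $d$ is super-exponential in $n$. In their diagonal example the condition is $d\geq n^{2n}$. At the other extreme, $X$ is a union of lines when $d\leq n-2$, so the asymptotic formulae of the circle method do not bear on $N_1(F;B)$. We know of no earlier bound for $N_1(F;B)$, valid for all $F$, whose exponent falls below $n-2$ by an unbounded amount.

Our main result is such a bound. Put
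$$
h_k=1+\frac12+\cdots+\frac1k,\qquad
\theta_n=\sum_{i=1}^{n-2}\ \max_{i\leq k\leq n-2}\ \frac{k+1}{k+h_k}.
$$

\begin{thm}\label{nolines}
For any non-zero form $F\in\Z[x_1,\ldots,x_n]$ of degree $d$ we have
$$
N_1(F;B)=O(B^{\theta_n+\ve}).
$$
Here $\theta_n<n-2$ for all $n\geq 4$, and for $n\geq 14$ we have
\begin{equation}\label{asymp}
\theta_n=1+\frac{(n-1)(n-3)}{n-2+h_{n-2}}
=n-1-\log n-\gamma+O\Big(\frac{\log^2n}{n}\Big).
\end{equation}
\end{thm}

Some values, rounded upwards, are as follows.
$$
\begin{array}{c|cccccc}
n&5&6&7&10&20&100\\ \hline
\theta_n&2.685&3.507&4.333&6.896&16.027&94.082
\end{array}
$$
The proof applies equally to any projective variety of dimension $n-2$, whatever its codimension. For $n=4$ our exponent is $13/7$, which is weaker than Salberger's. We stress that we do not prove the conjecture: our saving is about $\log n$, where it predicts about $n/2$.

One can also say something when $X$ is a union of lines. For $x\in X$ let $C_x$ be the union of $x$ and all lines in $X$ through $x$. It is enough that $C_x$ should have large codimension in $X$.

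\begin{thm}\label{fewlines}
Let $1\leq c\leq n-2$. The number of rational points $x\in X$ of height at most $B$ for which $\dim C_x\leq n-2-c$ is
$$
O\big(B^{\,n-1-c\,h_c/(c+h_c)+\ve}\big).
$$
\end{thm}

The exponent is $n-2-4/29$ for $c=3$, and it is $n-1-\log c+O(1)$ in general. Theorems \ref{nolines} and \ref{fewlines} are deduced in \S\ref{deduction}.

If the singular locus of $X$ is small we need not discard any points.

\begin{thm}\label{sing}
Suppose that the affine variety $\nabla F=\ma{0}$ has codimension at least $r$ in $\A^n$, where $3\leq r\leq d/2+1$. Then
$$
N(F;B)\ll B^{n-r/2+\ve}+B^{n-r+1+(r-2)d^{-1/(r-1)}+\ve}.
$$
\end{thm}

\begin{cor}\label{sharp}
Suppose that $\nabla F=\ma{0}$ has codimension at least $r\geq 3$. Then
$$
N(F;B)\ll B^{n-r/2+\ve}\qquad\mbox{if }d\geq 2^{r-1},
$$
and
$$
N(F;B)\ll B^{n-\lceil r/2\rceil+\ve}\qquad\mbox{if }d\geq 3^{r-1}.
$$
\end{cor}

For $n\geq4$ the form $x_1^d-x_2^d+\cdots\pm x_r^d$ shows that the exponent $n-\lceil r/2\rceil$ is best possible. So the second bound is always sharp, and the first is sharp for even $r$. For non-singular $F$ we may take $r=n$, which gives square-root cancellation with an exponential condition on $d$. We may also take $r=6$, which replaces Verzobio's condition $d\geq 50$ by $d\geq 32$ when $n\geq 6$. In a similar range we obtain slightly more than the conjecture asks for.

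\begin{thm}\label{smooth}
If $F$ is non-singular and $d\geq 2^n$ then $N_1(F;B)=O(B^{n/2-1+\ve})$.
\end{thm}

All of these results rest on one counting theorem. For an irreducible projective variety $W$ of dimension $k\geq1$ we define
$$
\mu(W)=\left\{\begin{array}{ll}
k(\deg W)^{1/k},&\mbox{if $W$ is a union of lines,}\\[1mm]
\max\{k(\deg W)^{1/k},\;k+h_k\},&\mbox{otherwise.}
\end{array}\right.
$$
The degree of a reducible variety will mean the sum of the degrees of its components.

\begin{thm}\label{main}
Let $Y\subseteq\bfP^N$ be a variety of dimension at most $m$ and degree at most $\delta$, and let $S\subseteq Y$ be a set of rational points of height at most $B$. Let $t_1\geq\cdots\geq t_m\geq0$. Assume one of the following, in which $W$ runs over all irreducible subvarieties of $Y$ that meet $S$ and have dimension $k\geq1$.
\begin{enumerate}
\item[(i)] We have $(k+1)/\mu(W)\leq t_k$ for every $W$.
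\item[(ii)] Each point of $S$ has the shape $[1,x_1,\ldots,x_N]$ with $x_i\in\Z$, and $k/\mu(W)\leq t_k$ for every $W$.
\end{enumerate}
Then
$$
\#S\ll_{N,\delta,\ve}B^{t_1+\cdots+t_m+\ve}.
$$
\end{thm}

The proof uses Heath-Brown's $p$-adic form \cite{annal} of the determinant method of Bombieri and Pila \cite{bp}. This places the points of $W$ in a residue class to a modulus of size $B^{t_k+\ve}$ on a divisor of $W$. Iterating with a fresh modulus in each dimension, as in \cite{sw} and \cite{elv}, leads to the exponent $\sum_k kt_k$. To reach $\sum_kt_k$ one has to use the same primes again on the divisor, which may well have singular reduction at those primes. For surfaces Salberger \cite[\S 3]{sal} overcomes this by comparing moduli that differ in one prime factor. In \S\ref{compare} we carry out his idea in all dimensions, with the help of Ramsey's theorem.

The harmonic numbers enter in \S\ref{orders}, through forms that vanish to unusually high order at a point of $W$. Salberger \cite{salcubic} exploits such extra vanishing for cubic surfaces, and our value $2+h_2=7/2$ corresponds to his exponent $12/7$. The average order of vanishing that we estimate is the invariant $\beta_x$ of McKinnon and Roth \cite{mr}. Our way of bounding it from below is related to the Chow weight estimates of Evertse and Ferretti \cite{ef}.

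\section{Preliminaries}\label{pre}

We collect here the standard facts that we need. We use B\'ezout's inequality freely, in the form $\deg(V\cap W)\leq\deg V\deg W$, together with its consequence that a variety in $\bfP^N$ defined by forms of bounded degree has bounded degree. For an irreducible variety $W\subseteq\bfP^N$ we write $R_D$ for the space of forms of degree $D$ in $X_0,\ldots,X_N$, modulo those that vanish on $W$.

\begin{lem}\label{basic}
Let $W\subseteq\bfP^N$ be irreducible, of dimension $k$ and degree $\delta$. Then the following hold, with implied constants depending only on $N$ and $\delta$.
\begin{enumerate}
\item[(i)] For $D\geq\delta$ the forms of degree $D$ that vanish on $W$ have no other common zero, and their gradients at any non-singular point of $W$ span a space of dimension $N-k$. In particular the singular locus of $W$ has degree $O(1)$.
\item[(ii)] If $k,D\geq1$ then $\dim R_D=\delta D^k/k!+O(D^{k-1})$.
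\item[(iii)] There are $O(B^k)$ points $[1,x_1,\ldots,x_N]\in W$ with $x_i\in\Z$ and $|x_i|\leq B$. For any prime $p$, the rational points of $W$ reduce to $O(p^k)$ points of $\bfP^N(\F_p)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $k<N$. For (i) one uses the hypersurfaces obtained as cones over $W$ with general linear vertices, as in Mumford \cite{mum}. In (ii) the lower bound comes from a finite birational projection onto a hypersurface of degree $\delta$ in $\bfP^{k+1}$. The upper bound follows from Chardin's inequality $\dim R_D\leq\delta\binom{D+k}{k}$, proved in \cite{chardin}.

For (iii), an affine variety of dimension at most $k$ and degree $\delta$, over any field, meets a finite non-empty product set $E^N$ in at most $\delta(\#E)^k$ points. This follows by induction, on fixing a non-constant coordinate on each component, and it gives the first assertion. The reduction of $W$ at a place above $p$ has dimension $k$ and degree at most $\delta$, by flatness. Taking $E=\F_p$ on each standard chart gives the second assertion.
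\end{proof}

\begin{lem}\label{union}
Let $Y\subset\bfP^N$ be a hypersurface of degree $d$. The closure of the union of all irreducible subvarieties of $Y$ of dimension $k$ and degree at most $\delta$ has degree $O_{N,d,\delta}(1)$.
\end{lem}

\begin{proof}
By the theory of Chow varieties, the pairs $(Y,y)$ for which $y$ lies in this union form a constructible set which depends only on $N,d,k,\delta$. The closures of the fibres of a constructible set have bounded degree.
\end{proof}

The next result is the usual consequence of the Lefschetz hyperplane theorem, by which the cohomology below the middle degree is generated by the hyperplane class.

\begin{lem}\label{lef}
On a non-singular projective hypersurface of dimension $m$ and degree $d$, every subvariety of pure dimension $k>m/2$ has degree divisible by $d$.
\end{lem}

Finally we state the form of Ramsey's theorem that we shall use.

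\begin{lem}\label{ramsey}
Given $m,J,M$ there is an integer $K$ with the following property. If the subsets of size at most $J$ of a set with $K$ elements are coloured with $m+1$ colours, then there are $M$ elements among whose subsets the colour depends only on the size.
\end{lem}

\section{Deduction of Theorems \ref{nolines} and \ref{fewlines}}\label{deduction}

Put $m=n-2$ and $\eta_k=(k+1)/(k+h_k)$. Let $S$ be the set of rational points of $X$ of height at most $B$ that lie on no line in $X$. A subvariety $W\subseteq X$ which meets $S$ is not a union of lines, so $\mu(W)\geq k+h_k$ when $\dim W=k\geq1$. Hence Theorem \ref{main}(i) applies with $t_i=\max_{i\leq k\leq m}\eta_k$, and it gives $N_1(F;B)\ll B^{\theta_n+\ve}$.

We have $\eta_1=1$ and $\eta_k<1$ for $k\geq 2$, whence $\theta_n<n-2$ for $n\geq4$. Since $1/\eta_k=1+(h_k-1)/(k+1)$, one finds that $\eta_{k+1}>\eta_k$ precisely when $h_k>2$, that is, when $k\geq4$. Moreover $\eta_{12}>6/7=\eta_2$. So for $m\geq12$ we have $t_i=\eta_m$ for all $i\geq2$, which gives (\ref{asymp}). This proves Theorem \ref{nolines}.

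For Theorem \ref{fewlines}, and again in \S\ref{last}, we pass to affine slices. Let $A$ be an invertible $n\times n$ integer matrix with entries $O(1)$. If $\x$ is counted by $N(F;B)$ then $\y=(\det A)A^{-1}\x$ is an integer vector of size $O(B)$ with $F(A\y)=0$. Given $r$, we fix $y_{r+1},\ldots,y_n$ in one of $O(B^{n-r})$ ways, and are left to count integer zeros of size $O(B)$ of the polynomial
\begin{equation}\label{slice}
f(y_1,\ldots,y_r)=F(A\y).
\end{equation}

Now let $x=[\x]$ satisfy $\dim C_x\leq n-2-c$. The variety $C_x$ consists of the points $[\ma{v}]$ for which $F(s\x+t\ma{v})$ vanishes identically in $s$ and $t$. It therefore has degree $O(1)$. For $0\leq i\leq c$, its join with $i$ points has dimension at most $n-2$ and degree $O(1)$, and so misses some rational point of height $O(1)$. We may thus choose the first $c+1$ columns of $A$ in turn, so that they span a $c$-dimensional projective space disjoint from $C_x$. Only $O(1)$ matrices $A$ are needed for all such points $x$.

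Take $r=c+1$ in (\ref{slice}). A line in $f=0$ through the point corresponding to $\x$ would give a non-zero vector $\ma{v}$, in the span of these columns, with $[\ma{v}]\in C_x$. So there is no such line, and in particular $f$ is not identically zero. We apply Theorem \ref{main}(ii) to the projective closure of $f=0$, taking $S$ to consist of the integer zeros of size $O(B)$ that lie on none of its lines. As $k/(k+h_k)$ increases with $k$, we may take $t_1=\cdots=t_c=c/(c+h_c)$. The total number of points $x$ is therefore
$$
\ll B^{n-c-1}\cdot B^{c^2/(c+h_c)+\ve},
$$
which is the bound in Theorem \ref{fewlines}.

\section{Orders of vanishing}\label{orders}

Let $W\subseteq\bfP^N$ be irreducible, of dimension $k\geq1$. For a non-singular point $x\in W$ and $G\in R_D$, let $\ord_xG$ be the order of vanishing at $x$ of $G$ as a section on $W$. We put
$$
w_D(x)=\sum_{e\geq1}\dim\{G\in R_D:\ord_xG\geq e\}.
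$$
Only the terms with $e\leq D\deg W$ can be non-zero. For any linearly independent elements of $R_D$, the sum of their orders at $x$ is at most $w_D(x)$. The goal of this section is the following estimate.

\begin{lem}\label{weight}
Let $\delta=\deg W$, and let $D$ be a multiple of $k!$. Then at every non-singular point $x\in W$ we have
$$
w_D(x)\geq\mu(W)\frac{\delta D^{k+1}}{(k+1)!}-O_{N,\delta}(D^k).
$$
\end{lem}

We begin with a special case of a theorem of Landsberg \cite{lands}, for which we include a short proof.

\begin{lem}\label{contact}
Let $V\subset\bfP^{k+1}$ be an irreducible hypersurface which is not a union of lines. Then through a general point of $V$ there are only finitely many lines that meet $V$ there with multiplicity at least $k+1$.
\end{lem}

\begin{proof}
The union of the lines in $V$ is closed, so a general point lies on none of them. Let $f=0$ be an irreducible affine equation for $V$. Consider the variety of pairs $(\y,\ma{v})$, with $\ma{v}\neq\ma{0}$, for which $t^{k+1}$ divides $f(\y+t\ma{v})$. Let $I$ be a component which dominates $V$. We must show that the general fibre of $I\to V$ has dimension at most 1.

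Take a general point $(\y,\ma{v})\in I$. Then $f(\y+t\ma{v})$ vanishes at $t=0$ to some finite order $j+1$ with $j\geq k$, and the order is at least $j+1$ throughout $I$. Put $\ma{g}(t)=\nabla f(\y+t\ma{v})$. Each tangent vector $(\ma{a},\ma{b})$ to $I$ at $(\y,\ma{v})$ satisfies
\begin{equation}\label{tangent}
(\ma{a}+t\ma{b})\cdot\ma{g}(t)\equiv0\pmod{t^{j+1}}.
\end{equation}
By generic smoothness, every $\ma{a}$ with $\ma{a}\cdot\ma{g}(0)=0$ occurs in such a tangent vector.

Let $U$ be the image of the linear map $\ma{a}\mapsto\ma{a}\cdot\ma{g}(t)$ in $\cQ[t]/(t^{j+1})$. If $U$ contains an element of order $i$, where $1\leq i\leq j$, then (\ref{tangent}) shows that it contains one of order $i-1$. The element $\ma{v}\cdot\ma{g}(t)$ is the derivative of $f(\y+t\ma{v})$, and so has order exactly $j$. Hence $U$ is the whole of $\cQ[t]/(t^{j+1})$. For $\ma{a}=\ma{0}$ the congruence (\ref{tangent}) therefore imposes $j$ independent conditions on $\ma{b}$. So the fibre has dimension at most $k+1-j\leq1$.
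\end{proof}

\begin{lem}\label{params}
Suppose that $W$ is not a union of lines, and let $y\in W$ be a general point. Then there are forms $z_1,\ldots,z_k$, with only finitely many common zeros on $W$, such that
$$
\deg z_j=j,\qquad\ord_yz_j\geq j+1,\qquad(1\leq j\leq k).
$$
\end{lem}

\begin{proof}
Let $\pi:W\to V\subset\bfP^{k+1}$ be a finite birational linear projection. A line in $V$ through a general point would lift to a curve of degree 1 in $W$. Hence $V$ is not a union of lines. Choose coordinates with $\pi(y)=[1,0,\ldots,0]$, and write the equation of $V$ as
$$
\sum_{i\geq1}X_0^{\delta-i}\Phi_i(X_1,\ldots,X_{k+1})=0,
$$
where $\delta=\deg V$, and $\Phi_i$ is a form of degree $i$ which is zero for $i>\delta$. Put
$$
G_j=X_0^{j-1}\Phi_1+X_0^{j-2}\Phi_2+\cdots+\Phi_j.
$$
On the chart $X_0=1$ of $V$ we have $G_j=-\sum_{i>j}\Phi_i$, which vanishes to order at least $j+1$ at $\pi(y)$. The common zeros of $G_1,\ldots,G_k$ are those of $\Phi_1,\ldots,\Phi_k$. By Lemma \ref{contact} they form finitely many lines through $\pi(y)$. None of these lies in $V$, so they meet $V$ in a finite set. We take $z_j=G_j\circ\pi$.
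\end{proof}

\begin{proof}[Proof of Lemma \ref{weight}]
Vanishing to order $e$ at $x$ imposes at most $\binom{e+k-1}{k}$ linear conditions. Thus Lemma \ref{basic}(ii) gives
$$
w_D(x)\geq\sum_{1\leq e\leq\delta^{1/k}D}\Big(\frac{\delta D^k-e^k}{k!}-O(D^{k-1})\Big)
=k\delta^{1/k}\frac{\delta D^{k+1}}{(k+1)!}-O(D^k).
$$

It remains to obtain the constant $k+h_k$ when $W$ is not a union of lines. Each term of $w_D(x)$ is the dimension of the kernel of a map from $R_D$ to a bundle of jets, and so is upper semi-continuous on the non-singular locus. It therefore suffices to bound $w_D(y)$ at a general point $y$.

Take $z_1,\ldots,z_k$ as in Lemma \ref{params}, and let $z_0$ be a linear form which is non-zero at their common zeros on $W$. Put $a=k!$ and
$$
u_0=z_0^a,\qquad u_j=z_j^{a/j}\quad(1\leq j\leq k).
$$
These forms have degree $a$ and no common zero on $W$. So they define a finite morphism $W\to\bfP^k$ of degree $\rho=a^k\delta$. The function field of $W$ is generated by the quotients $v/u_0$, where $v$ runs over forms of degree $a$. For general $v$, therefore, $v/u_0$ is a primitive element over the function field of $\bfP^k$.

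We may assume that $D=a(E+\rho)$ with $E\geq0$, since the lemma is trivial for bounded $D$. The forms
$$
v^iu_0^{\rho-i}\,u_0^{\alpha_0}u_1^{\alpha_1}\cdots u_k^{\alpha_k},
\qquad(0\leq i<\rho,\quad\alpha_0+\cdots+\alpha_k=E),
$$
are then linearly independent in $R_D$. Each $\alpha_j$ has mean value $E/(k+1)$, and $\ord_yu_j\geq a(1+1/j)$ for $j\geq1$. Hence
$$
w_D(y)\geq\rho\binom{E+k}{k}\frac{E}{k+1}\sum_{j=1}^ka\Big(1+\frac1j\Big)
\geq(k+h_k)\frac{\delta(aE)^{k+1}}{(k+1)!}.
$$
Since $aE=D-O(1)$, this completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main} --- a single modulus}\label{single}

In this section and the next, $S$ is the set in Theorem \ref{main}. For an irreducible variety $W$ of dimension $k\geq1$ we put $\kappa=k+1$ in case (i) and $\kappa=k$ in case (ii), and we write $\tau(W)=\kappa/\mu(W)$. For $x\in S$ and square-free $q$, let $S(q,x)$ be the set of points of $S$ that have the same reduction as $x$ in $\bfP^N(\F_p)$ for every prime $p\mid q$. We call this the class of $x$ modulo $q$.

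\begin{lem}\label{det}
Given $N,\delta,\ve$, there are positive integers $D$ and $C$ such that the following holds for $B\geq C$. Let $W\subseteq\bfP^N$ be irreducible, of positive dimension and of degree at most $\delta$. Let $x\in S$ be a non-singular point of $W$. Then there is a positive integer $\Delta\leq B^C$ with this property: if $q\geq B^{\tau(W)+\ve}$ is square-free and coprime to $\Delta$, then some form of degree $D$ vanishes on $W\cap S(q,x)$ but not on $W$.
\end{lem}

\begin{proof}
Let $k=\dim W$, and let $D\geq\delta$ be a multiple of $N!$. Put $s=\dim R_D$, and choose monomials $M_1,\ldots,M_s$ forming a basis of $R_D$. In case (i) let $E=Ds$. In case (ii), multiplication by $X_0$ embeds $R_{j-1}$ in $R_j$. We may therefore choose the basis so that exactly $\dim R_j$ of the monomials have degree at most $j$ in $X_1,\ldots,X_N$, for each $j\leq D$. We then let $E=\sum_{j=0}^{D-1}(s-\dim R_j)$, which is the sum of these degrees. In either case, if $\y_1,\ldots,\y_s$ are primitive vectors representing points of $S$, we have
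\begin{equation}\label{size}
|\det(M_i(\y_j))|\leq s!\,B^E,\qquad
E=\kappa\,\frac{D^{k+1}\deg W}{(k+1)!}+O(D^k),
\end{equation}
by Lemma \ref{basic}(ii). Put $w=w_D(x)$. By Lemma \ref{weight} we can fix $D$, in terms of $N,\delta,\ve$ alone, so that $w\geq1$ and
\begin{equation}\label{ratio}
E\leq(\tau(W)+\ve/2)w.
\end{equation}

If some form of degree $D$ vanishes on all of $W\cap S$ but not on $W$, we take $\Delta=1$. Suppose that there is no such form. Then the forms of degree $D$ that vanish on $W$ are the solutions of a system of linear equations with integer coefficients of modulus at most $B^D$. By Cramer's rule this space has a basis of integral forms with coefficients $B^{O(1)}$.

Let $\x$ be a primitive vector representing $x$, and choose $l$ with $x_l\neq0$. By Lemma \ref{basic}(i) we can select $N-k$ forms from our basis, and $N-k$ variables other than $X_l$, whose Jacobian determinant $\mathcal{J}$ at $\x$ is non-zero. These forms define $W$ near $x$. We take $\Delta=|x_l\mathcal{J}|$, so that $\Delta\leq B^C$ for a suitable $C$.

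We use the affine coordinates $X_i/X_l-x_i/x_l$. The implicit function theorem expresses the $N-k$ selected coordinates on $W$ as power series in the other $k$, which we call $\ma{u}$. These series have coefficients in $\Z[1/\Delta]$ and no constant terms. So for any integral form $G$ of degree $D$, the function $G/X_l^D$ on $W$ is a power series in $\ma{u}$ with coefficients in $\Z[1/\Delta]$, whose order is $\ord_xG$. Now let $p\nmid\Delta$, and let $\y$ be a primitive vector representing a point of $W\cap S(p,x)$. By the uniqueness in Hensel's lemma, this point is obtained by substituting some $\ma{u}\in(p\Z_p)^k$ into the series. It follows that
\begin{equation}\label{divides}
p^{\,\ord_xG}\mid G(\y).
\end{equation}

The condition $\ord_xG\geq e$ is given by linear equations with rational coefficients. So for $e=1,2,\ldots$ it defines a descending chain of primitive sublattices of $\Z M_1+\cdots+\Z M_s$, whose ranks add up to $w$. A basis $G_1,\ldots,G_s$ of the whole lattice adapted to this chain has $\sum_i\ord_xG_i=w$. If $\y_1,\ldots,\y_s$ represent points of $W\cap S(q,x)$, then (\ref{divides}) shows that $q^w$ divides
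$$
\det(G_i(\y_j))=\pm\det(M_i(\y_j)).
$$
However (\ref{ratio}) gives $q^w\geq B^{E+\ve/2}$, which exceeds $s!B^E$ if $C$ is large enough. By (\ref{size}) all of these determinants vanish. Hence a non-trivial linear combination of $M_1,\ldots,M_s$ vanishes on $W\cap S(q,x)$. It does not vanish on $W$, since the $M_i$ form a basis of $R_D$.
\end{proof}

The important point is that $\Delta$ does not depend on $q$. It does depend on $W$, however, and the varieties $W$ that we meet will be constructed from $q$. The next section shows how to break this circle.

\section{Proof of Theorem \ref{main} --- comparing moduli}\label{compare}

Implied constants in this section depend on $N,\delta,\ve$. We may assume that $1\leq m\leq N$, that $\ve<1$, and that $B$ is large. Since $\tau(W)\leq2$ for every $W$, we may also assume that $t_1\leq2$. Put
$$
P=B^\ve,\qquad J=\lceil2/\ve\rceil+m.
$$
Let $\mcp$ be a set of $K$ primes in $[P,2P]$, where $K=O(1)$ will be chosen later. By a modulus of level $j$ we mean a product of $j$ distinct primes from $\mcp$, where $0\leq j\leq J$.

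Call a collection of irreducible varieties \emph{saturated} if it contains the components of the intersection of any two members, and the components of the singular locus of any member. Every finite collection generates a smallest saturated one. Each new member arises from one or two members of larger dimension. So by descending induction on the dimension, using B\'ezout's inequality and Lemma \ref{basic}(i), the number and degrees of the members are bounded in terms of $N$ and of the number and degrees of the generators.

For each modulus $q$ of level $j$ and each $x\in S$ we shall construct a saturated collection $\mcf(q,x)$ of subvarieties of $Y$. It will depend only on $q$ and the class $S(q,x)$. It will have at most $\delta_j$ members, each of degree at most $\delta_j$, where $\delta_j$ depends only on $N,\delta,\ve$ and $j$. In particular $\delta_j$ will not depend on $K$.

We let $\mcf(1,x)$ be generated by the components of $Y$. Suppose that $j\geq1$, and let $D_j$ and $C_j$ be the constants of Lemma \ref{det} for varieties of degree at most $\delta_{j-1}$. As generators for $\mcf(q,x)$ we first take every member $W$ of every collection $\mcf(q/p,x)$, for $p\mid q$. For each such $W$ we then ask whether there is a form of degree $D_j$ which vanishes on $W\cap S(q,x)$ but not on $W$. If there is, we choose one, depending only on $W$, $q$ and the class, and we add the components of its zero set on $W$ to the list of generators. The existence of $\delta_j$ follows by induction.

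Since $\mcf(q,x)$ is saturated, it has a unique smallest member containing $x$, and $x$ is a non-singular point of that member. We denote it by $W(q,x)$. If $q$ has level $j$ and $p\mid q$, the construction gives two further properties.
\begin{enumerate}
\item[(a)] We have $W(q,x)\subseteq W(q/p,x)$.
\item[(b)] If $W(q,x)=W(q/p,x)=W$, then every form of degree $D_j$ which vanishes on $W\cap S(q,x)$ vanishes on $W$.
\end{enumerate}
Indeed, if (b) failed then $x$ would lie on a member of $\mcf(q,x)$ properly contained in $W$.

\begin{lem}\label{chain}
For a suitable $K=O(1)$ the following holds. For each $x\in S$ there are distinct primes $p_1,\ldots,p_J\in\mcp$ such that the dimensions $k_j=\dim W(p_1\cdots p_j,x)$ satisfy $k_J=0$ and
\begin{equation}\label{sum}
\ve\sum_{j=0}^{J-1}k_j\leq t_1+\cdots+t_m+m(m+1)\ve.
\end{equation}
\end{lem}

\begin{proof}
Let $M=J+\lceil\max_jC_j/\ve\rceil$, and take $K$ from Lemma \ref{ramsey}. Given $x$, colour each modulus $q$ by the dimension of $W(q,x)$. We obtain a set $\mcp_x\subseteq\mcp$ of $M$ primes such that, for moduli composed of these primes, the dimension depends only on the level $j$. Call it $k_j$. From now on we use only moduli composed of primes in $\mcp_x$. By (a) we have $m\geq k_0\geq\cdots\geq k_J$.

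We claim that
\begin{equation}\label{plateau}
k_{j-1}=k_j=k\geq1\quad\Longrightarrow\quad j\ve<t_k+\ve.
\end{equation}
Suppose that $k_{j-1}=k_j=k\geq1$. As our varieties are irreducible, (a) shows that $W(q,x)=W(q/p,x)$ for every $q$ of level $j$ and every $p\mid q$. Any two moduli of level $j$ can be joined by a sequence of steps, each of which removes one prime and inserts another. Hence $W(q,x)$ is the same variety $W$ for all $q$ of level $j$. It has degree at most $\delta_{j-1}$, it is non-singular at $x$, and $\tau(W)\leq t_k$ by hypothesis.

Now apply Lemma \ref{det} to $W$ and $x$. The resulting integer $\Delta\leq B^{C_j}$ has at most $C_j/\ve$ prime factors in $\mcp$. By the choice of $M$ there is therefore a modulus $q$ of level $j$ which is coprime to $\Delta$. We have $q\geq B^{j\ve}$. If $j\ve\geq t_k+\ve$, then Lemma \ref{det} produces a form which contradicts (b). This proves (\ref{plateau}).

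Fix $i$ with $1\leq i\leq m$, and put $j_i=\lceil t_i/\ve\rceil$, so that $j_i+m\leq J$. If $j>j_i$ and $k_j\geq i$, then $j\ve\geq t_i+\ve\geq t_{k_j}+\ve$, and (\ref{plateau}) gives $k_j<k_{j-1}$. This cannot happen for all of $j=j_i+1,\ldots,j_i+m$. Hence $k_{j_i+m}<i$. Taking $i=1$ shows that $k_J=0$. In general, the number of $j\geq0$ with $k_j\geq i$ is at most $j_i+m\leq t_i/\ve+m+1$. Summing over $i$ gives (\ref{sum}). Any $J$ distinct primes from $\mcp_x$ will now serve for $p_1,\ldots,p_J$.
\end{proof}

There are $O(1)$ possibilities for the primes $p_1,\ldots,p_J$ and the dimensions $k_0,\ldots,k_J$ in Lemma \ref{chain}. Fix one of them, and let $S'$ be the set of $x\in S$ to which it applies. The points of $S'$ in a given class modulo $p_1\cdots p_j$ lie on at most $\delta_j$ varieties of dimension $k_j$ and degree at most $\delta_j$. For $j<J$, Lemma \ref{basic}(iii) shows that they fall into $O(P^{k_j})$ classes modulo $p_1\cdots p_{j+1}$. For $j=J$ there are $O(1)$ points in each class, because $k_J=0$. Therefore
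$$
\#S'\ll P^{k_0+\cdots+k_{J-1}}\leq B^{t_1+\cdots+t_m+m(m+1)\ve},
$$
by (\ref{sum}). Theorem \ref{main} follows, with a smaller initial choice of $\ve$.

\section{Geometry of subvarieties of small degree}\label{geometry}

To prove Theorem \ref{sing} we need to know that subvarieties of small degree cannot sweep out too much of the hypersurface. Results of this type were given for curves on surfaces by Colliot-Th\'el\`ene \cite[Appendix]{annal}, and for linear spaces by Starr \cite[Appendix]{bhb2} and Beheshti \cite{beh}. We require one for arbitrary subvarieties. We write $\T_yZ$ for the projective tangent space to $Z$ at a non-singular point $y$.

\begin{lem}\label{sweep}
Let $Y\subset\bfP^r$ be defined by a form $\Phi$ of degree $d\geq2$, and suppose that $\nabla\Phi$ vanishes at only finitely many points of $\bfP^r$. Let $Z\subseteq Y$ be irreducible, of dimension $z$. Suppose that the irreducible subvarieties of $Z$ of dimension $k$ and degree at most $\delta$ have dense union in $Z$. If $z+k>r$ then
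$$
d\leq z+\delta-1.
$$
\end{lem}

\begin{proof}
Put $e=r-z$, so that $1\leq e<k$. We shall estimate in two ways the degree of the ramification divisor of a projection $Z\to\bfP^z$ along an $e$-dimensional subvariety.

We start with curves. By stratifying the Chow variety, we may parameterise the irreducible curves of degree at most $\delta$ in $Z$ by finitely many smooth varieties $T$. Each of these carries a smooth projective family of curves $\mathcal{C}\to T$, and a morphism $\phi:\mathcal{C}\to Z$ whose restriction to any fibre is the normalisation of the corresponding curve. By generic smoothness there is a dense open set $U\subseteq Z$, consisting of non-singular points of both $Z$ and $Y$, over which every $\phi$ is smooth.

Let $\Lambda$ be a linear space of dimension $e-1$ disjoint from $Z$, and let $\pi:Z\to\bfP^z$ be the projection from $\Lambda$. The ramification locus of $\pi$ in $U$ is
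$$
R=\{y\in U:\T_yZ\cap\Lambda\neq\emptyset\},
$$
and it is locally defined by one equation. We claim that if $C\subset Z$ is an irreducible curve of degree at most $\delta$ which meets $U\setminus R$, then
\begin{equation}\label{hurwitz}
\#(C\cap R)\leq(z+\delta-2)\deg C.
\end{equation}
Let $\widetilde C$ be the corresponding fibre of $\mathcal{C}\to T$, and let $g$ be its genus. At a general point of $\widetilde C$ the differential of $\pi\circ\phi$ is surjective, and it is non-zero along $\widetilde C$. So we may replace $T$ by a smooth locally closed subvariety of dimension $z-1$, passing through the parameter of $C$, in such a way that $\pi\circ\phi$ is \'etale at that point. The Jacobian determinant of $\pi\circ\phi$ then restricts to a non-zero section of $K_{\widetilde C}\otimes\phi^*\mathcal{O}(z+1)$, which vanishes at each point above $C\cap R$. This bundle has degree $2g-2+(z+1)\deg C$. Since $2g-2\leq(\deg C-3)\deg C$, the claim follows.

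By hypothesis some point $y_0\in U$ lies on an irreducible subvariety of $Z$ of dimension $k$ and degree at most $\delta$. Cut this by $k-e\geq1$ general hyperplanes through $y_0$, and let $W$ be a component containing $y_0$. Then $W$ has dimension $e$ and degree at most $\delta$, and it avoids the finitely many singular points of $Y$.

Now choose general vectors $\ma{v}_1,\ldots,\ma{v}_e$, and take $\Lambda$ to be their span. Then $\Lambda$ misses both $Z$ and $\T_{y_0}Z$, so that $y_0\notin R$. The partial derivatives of $\Phi$ have no common zero on $W$, and hence define a finite morphism on $W$. By Bertini's theorem the equations
\begin{equation}\label{polars}
\ma{v}_1\cdot\nabla\Phi=\cdots=\ma{v}_e\cdot\nabla\Phi=0
\end{equation}
have exactly $(d-1)^e\deg W$ distinct solutions on $W$, all lying in $U$. At such a point $y$, the hyperplane $\T_yY$ contains both $\Lambda$ and $\T_yZ$. Their dimensions add up to $r-1$, so they meet. Thus all the solutions lie in $R$.

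Let $R_W$ be the closure of $R\cap W$, which has pure dimension $e-1$. A general linear section of $W$ of dimension 1 is an irreducible curve of degree $\deg W$. It meets $U\setminus R$, and it meets $R$ in $\deg R_W$ points. Hence (\ref{hurwitz}) gives
$$
\deg R_W\leq(z+\delta-2)\deg W.
$$
On the other hand, $e-1$ general linear combinations of the forms in (\ref{polars}) cut $R_W$ in a finite set, and this set contains all the solutions. By B\'ezout's inequality,
$$
(d-1)^e\deg W\leq(d-1)^{e-1}\deg R_W.
$$
The last two bounds show that $d-1\leq z+\delta-2$, as required.
\end{proof}

\section{Proof of Theorems \ref{sing} and \ref{smooth}}\label{last}

We begin with Theorem \ref{sing}. The singular locus of $X$ has dimension at most $n-r-1$. By Bertini's theorem, the restriction of $F$ to a general $r$-dimensional vector subspace is therefore a non-singular form. So the discriminant of the restriction of $F$ to the span of the first $r$ columns of $A$ is a non-zero polynomial, of degree $O(1)$, in the entries of $A$. We choose an integer matrix $A$ with entries $O(1)$ at which neither this polynomial nor $\det A$ vanishes. Each polynomial $f$ in (\ref{slice}) then has degree $d$ and a non-singular leading form.

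Let $Y\subset\bfP^r$ be the closure of $f=0$, and let $Y_\infty$ be its section at infinity. Since $Y_\infty$ is non-singular, $Y$ has only finitely many singular points. Let $S\subset Y$ be the set of integer zeros of $f$ of size $O(B)$, and put $\eta=d^{-1/(r-1)}$. As there are $O(B^{n-r})$ polynomials $f$, it will suffice to show that
\begin{equation}\label{goal}
\#S\ll B^{r/2+\ve}+B^{1+(r-2)\eta+\ve}.
\end{equation}

Call an irreducible subvariety $W\subseteq Y$ of dimension $k\geq1$ \emph{small} if $\deg W<d^{k/(r-1)}$. If $k>r/2$, then Lemma \ref{lef}, applied on $Y_\infty$ to $W$ or to the components of its section at infinity, shows that $\deg W\geq d$. So small varieties have $k\leq r/2$. For $k\geq1$ let $Z_k$ be the closure of the union of the small varieties of dimension $k$, and put $Z_0=Y$. By Lemma \ref{union} each $Z_k$ has degree $O(1)$.

We claim that
\begin{equation}\label{dim}
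\dim Z_k\leq r-k,\qquad(1\leq k\leq r/2).
\end{equation}
This is trivial for $k=1$. If $k\geq2$ then $r\geq4$ and $k/(r-1)\leq2/3$. Hence the small varieties have degree at most some $\delta<d^{2/3}\leq d/2+1$. Each component of $Z_k$ is the closure of the union of those small varieties of dimension $k$ which it contains. If (\ref{dim}) failed, Lemma \ref{sweep} would give $d\leq r-2+\delta<r-1+d/2$. This contradicts the hypothesis $r\leq d/2+1$.

Let $S_k$ be the set of $x\in S$ for which $k$ is the largest index with $x\in Z_k$. Let $W\subseteq Z_k$ be irreducible, of dimension $i\geq1$, and suppose that it meets $S_k$. We always have $i/\mu(W)\leq(\deg W)^{-1/i}\leq1$. If $i>k$ then $W$ is not small, so that $i/\mu(W)\leq\eta$. We may therefore apply Theorem \ref{main}(ii) to $Z_k$, with $t_i=1$ for $i\leq k$ and $t_i=\eta$ for $i>k$. In view of (\ref{dim}) we obtain
\begin{equation}\label{Sk}
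\#S_0\ll B^{(r-1)\eta+\ve},\qquad
\#S_k\ll B^{k+(r-2k)\eta+\ve}\quad(1\leq k\leq r/2).
\end{equation}
The second exponent is linear in $k$, so it is at most the larger of its values at $k=1$ and $k=r/2$. Moreover $(r-1)\eta\leq1+(r-2)\eta$. This proves (\ref{goal}), and with it Theorem \ref{sing}.

We turn to Corollary \ref{sharp}. If $d\geq2^{r-1}$ then $r\leq d/2+1$ and $\eta\leq1/2$, so the first assertion is immediate. For the second we may suppose that $r$ is odd and that $\eta\leq1/3$. The exponents in (\ref{Sk}) are then at most $(r-1)/2+\ve$, except when $k=(r-1)/2$. For this value of $k$ we show directly that each component $Z$ of $Z_k$ contains $O(B^{k+\ve})$ points of $S$.

By (\ref{dim}) and Lemma \ref{basic}(iii) we may assume that $\dim Z=k+1$, and that $Z$ does not lie at infinity. We may also assume that $Z$ is defined over $\Q$, since otherwise its rational points lie on its intersection with a conjugate. We now use a theorem of Vermeulen \cite[Theorem 1.2]{verm}. It states that an irreducible variety in $\A^r$, defined over $\Q$, of dimension $k+1$ and degree $\delta\geq4$, has $O_{r,\delta,\ve}(B^{k+\ve})$ integer points of size at most $B$, unless it is the preimage of a curve under a linear map $\A^r\to\A^{r-k}$. In our case every component of $Z\cap Y_\infty$ has dimension $k>(r-2)/2$, and so has degree at least $d$ by Lemma \ref{lef}. In particular $\deg Z\geq d\geq 4$. If $Z$ were the preimage of a curve, these components would be linear spaces. So Vermeulen's theorem applies, and $\#S\ll B^{(r-1)/2+\ve}$. This completes the proof of the corollary.

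Finally we prove Theorem \ref{smooth}, working on $X$ itself. Put $m=n-2$. This time we call an irreducible subvariety $W\subseteq X$ of dimension $k\geq1$ small if $\deg W<(2+2/k)^k$. Thus a small variety has degree less than $3\cdot2^m$, and any other has $(k+1)/\mu(W)\leq1/2$. Define $Z_k$ as before, with $Z_0=X$.

Suppose that $k\geq1$, and that $Z_k$ has a component of dimension $z>m-k$. The cone over $X$ in $\bfP^n$ has just one singular point. Applying Lemma \ref{sweep} to the cones over our varieties, which have dimensions $z+1$ and $k+1$, we find that
$$
d<z+3\cdot2^m\leq m+3\cdot2^m<2^n.
$$
This is a contradiction. Hence $\dim Z_k\leq m-k$, and $Z_k$ is empty unless $k\leq m/2$.

Divide the points counted by $N_1(F;B)$ according to the largest $k$ for which they lie on $Z_k$. A subvariety of dimension $i\geq1$ through such a point is not a union of lines, so $(i+1)/\mu(W)\leq(i+1)/(i+h_i)\leq1$. If $i>k$ it is not small either. Theorem \ref{main}(i) therefore applies to $Z_k$, with $t_i=1$ for $i\leq k$ and $t_i=1/2$ for $k<i\leq m-k$. These numbers add up to $m/2$. Hence $N_1(F;B)\ll B^{n/2-1+\ve}$, as claimed.

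\end{document}
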